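\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ee}{\mathbf e}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Clausen functions, the circle method\\ and Zagier's original conjecture on $\zeta_F(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
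\maketitle
\tableofcontents

\begin{abstract}
We prove Zagier's conjecture of 1986, together with its analogue in odd weight. For every number field $F$ of degree $d$ and every $n\ge2$ one has, up to a non-zero rational factor,
\[
\zeta_F(n)\sim\pi^{n(d-d_n)}|d_F|^{-1/2}\det(a_{ij}),\qquad 1\le i,j\le d_n=\operatorname{rk}K_{2n-1}(F),
\]
where the $a_{ij}$ are rational combinations of values of the single-valued $n$-logarithm at algebraic points \emph{of the unit circle}. For $n=4$ this strengthens the formula of Goncharov and Rudenko, in which the arguments are unrestricted.

The points can be taken in any given arc, of degree at most $2d^2$, and of height polynomial in the discriminant. The same theorem gives the usual form of Zagier's conjecture with such a height bound, which is optimal apart from the exponent. The proof uses the circle method and random products of many algebraic integers.
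\end{abstract}

\section{Introduction and the plan of the proof}

\subsection{Clausen functions and algebraic $K$-theory}

\paragraph{1. The functions.} Let $\Li_n$ be the classical polylogarithm, and let $\Re_n$ denote the real part for odd $n$ and the imaginary part for even $n$. For $n\ge2$ the function
\[
\LL_n(z)=\Re_n\sum_{k=0}^{n-1}\frac{2^kB_k}{k!}\log^k|z|\;\Li_{n-k}(z),
\]
where the $B_k$ are the Bernoulli numbers, is single valued. It satisfies
\begin{equation}\label{sym}
\LL_n(\bar z)=\LL_n(1/z)=(-1)^{n-1}\LL_n(z).
\end{equation}
Its restriction to the unit circle is the \emph{Clausen function}
\[
\Cl_n(\theta)=\LL_n(e^{i\theta})=\sum_{k\ge1}\frac{\sin k\theta}{k^n}\quad(n\text{ even}),\qquad
\sum_{k\ge1}\frac{\cos k\theta}{k^n}\quad(n\text{ odd}).
\]

\paragraph{2. Two conjectures of Zagier.} Let $F$ be a number field of degree $d=r_1+2r_2$ and discriminant $d_F$. Put $d_n=r_2$ for even $n$ and $d_n=r_1+r_2$ for odd $n$. Choose embeddings $\sigma_1,\dots,\sigma_{d_n}$ representing the complex places, respectively all infinite places. The sign $\sim$ means equality up to a factor in $\Q^\times$, and $h$ is the absolute logarithmic height.

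Zagier \cite{Z86} expressed $\zeta_F(2)$ through products of $r_2$ values $\Cl_2(\theta)$ with $e^{i\theta}$ algebraic. He conjectured the same for every even $n$, and proved it for abelian fields. (His functions $A_m$ satisfy $A_m(\cot\theta)=\Cl_{2m}(2\theta)$.) His later and better known conjecture \cite{Z91} prescribes a determinant, but no longer confines the arguments to the circle.

The later conjecture was proved for $n=3$ by Goncharov \cite{G95} and for $n=4$ by Goncharov and Rudenko \cite{GR}. Kupers, Rudenko and Sierra \cite{KRS2} obtained a formula for all $n$ in terms of \emph{multiple} polylogarithms. In weight two Kummer's identity moves any argument to the circle. No such identity is available in higher weight, so these results leave the original conjecture open already for $\zeta_F(4)$. Our first result settles it.

\begin{theorem}\label{clausen}
Let $n\ge2$, let $J\subset\R$ be a non-empty open interval, and let $F$ be a number field of degree $d$. Then
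\[
\zeta_F(n)\sim\pi^{n(d-d_n)}|d_F|^{-1/2}\det(a_{ij})_{1\le i,j\le d_n},
\]
where each $a_{ij}$ is a $\Q$-linear combination of numbers $\Cl_n(\theta)$ with $\theta\in J$ and $e^{i\theta}$ algebraic. One can require that $e^{i\theta}$ has degree at most $2d^2$ and that $h(e^{i\theta})\le C\log(2|d_F|)$, where $C=C(n,d,J)$.
\end{theorem}

It follows from a statement about $K$-theory, which needs some preparation.

\paragraph{3. Admissible elements.} Let $L$ be a number field and $y=\sum c_x\{x\}\in\Q[L-\{0,1\}]$. Below, $P_j$ runs over all products of $j$ homomorphisms $L^\times\to\Q$, and $\sigma$ over all embeddings $L\to\C$. We call $y$ \emph{$n$-admissible} if
\begin{align*}
(A_1)\qquad&\sum c_xP_{n-2}(x)\;x\wedge(1-x)=0\quad\text{in }\Lambda^2L^\times\otimes\Q,\\
(A_k)\qquad&\sum c_xP_{n-k}(x)\,\LL_k(\sigma x)=0\qquad(2\le k<n).
\end{align*}
This is the inductive condition of \cite{Z91}, written out. We use the following known facts about the suitably normalized regulator $r_n:K_{2n-1}(\C)\to\R$.

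\begin{theorem}[Borel \cite{B74,B77}, Beilinson \cite{Bei}, Beilinson--Deligne \cite{BD}, de Jeu \cite{dJ}]\label{known}
Let $n\ge2$.

a) The map $\xi\mapsto(r_n(\sigma\xi))_\sigma$ identifies $K_{2n-1}(L)\otimes\R$ with the space of real vectors $(a_\sigma)$ such that $a_{\bar\sigma}=(-1)^{n-1}a_\sigma$.

b) If $(\xi_j)$ is a basis of $K_{2n-1}(F)_\Q$, then $\zeta_F(n)\sim\pi^{n(d-d_n)}|d_F|^{-1/2}\det(r_n(\sigma_i\xi_j))$.

c) For each $n$-admissible $y$ there is a class $[y]\in K_{2n-1}(L)_\Q$ with $r_n(\sigma[y])=\LL_n(\sigma y)$ for all $\sigma$.
\end{theorem}

By a), the class $[y]$ is unique and depends linearly on $y$.

\paragraph{4. Main results.} Let $E$ be either a quadratic extension of $F$ or the split algebra $F\times F$. Denote its involution by $w\mapsto w^*$, and put
\[
\tr w=w+w^*,\qquad D=|d_E|,\qquad F_\infty=F\otimes\R,\qquad E_\infty=E\otimes\R.
\]
Let $T$ be the torus $xx^*=1$ over $F$. We define a field $L\supset T(F)$ and a space $K^T$ as follows.
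\begin{itemize}
\item If $E$ is a field, then $L=E$, and $K^T$ is the $(-1)^{n-1}$-eigenspace of $*$ on $K_{2n-1}(E)_\Q$.
\item If $E$ is split, then $L=F$, the first projection identifies $T(F)$ with $F^\times$, and $K^T=K_{2n-1}(F)_\Q$.
\end{itemize}
By (\ref{sym}), the class of an admissible element supported on $T(F)$ lies in $K^T$. We show that this is the only restriction. Let $\Omega\subset T(F_\infty)$ be a non-empty open set on which $1-x$ is invertible.

\begin{theorem}\label{main}
Let $n\ge2$. Every element of $K^T$ is the class of an $n$-admissible element supported on
\begin{equation}\label{X}
X=\{x\in T(F)\cap\Omega:\ h(x)\le C\log 2D\}.
\end{equation}
The constant $C$ depends only on $n$ and the isomorphism class of the triple $(F_\infty,E_\infty,\Omega)$.
\end{theorem}

\begin{corollary}\label{det}
For any number field $F$ and any $n\ge2$ there are $n$-admissible $y_1,\dots,y_{d_n}\in\Q[F]$, with arguments of height at most $C(n,d)\log(2|d_F|)$, such that
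\[
\zeta_F(n)\sim\pi^{n(d-d_n)}|d_F|^{-1/2}\det\bigl(\LL_n(\sigma_iy_j)\bigr).
\]
If $F$ is a CM field, all conjugates of all arguments can be taken on the unit circle.
\end{corollary}

The height bound has the right order. Indeed, if $F$ is imaginary quadratic and $n$ is even, some argument $x$ must be irrational, and then $h(x)\ge\frac14\log(|d_F|/4)$.

\paragraph{5. What is not proved.} We use Zagier's notion of admissibility. The notion in \cite{G95,GR} asks in addition that the relations in lower weights come from functional equations with rational arguments. We do not prove this stronger property, and we say nothing about fields of positive transcendence degree. We also do not know whether the height can be bounded by $C(n)$ times the logarithm of twice the root discriminant.

\subsection{Continuous functions are independent of valuations}

\paragraph{1. The key theorem.} A \emph{polynomial} on the group $E^\times$ will mean a real polynomial in finitely many homomorphisms $E^\times\to\R$. No continuity is assumed, so valuations are allowed. For $R=E$ or $F$, let $\Log:R_\infty^\times\to V_R$ be the map $w\mapsto(\log|w_v|)_v$, where $V_R$ has one real coordinate for each infinite place $v$ of $R$.

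\begin{theorem}\label{indep}
Let $g_1,\dots,g_r$ be continuous real functions on $\Omega$. Assume that an identity $\sum_jM_j(\Log(1-x))g_j(x)=0$ on $\Omega$, with polynomials $M_j$ on $V_E$, forces all $M_j$ to vanish. Then there is a constant $C$, depending only on $n$, $(F_\infty,E_\infty,\Omega)$ and the $g_j$, with the following property. If $f_1,\dots,f_r$ are polynomials of degree at most $n$ on $E^\times$, and
\[
\sum_jf_j(1-x)\,g_j(x)=0\qquad\text{for all $x$ in the set (\ref{X})},
\]
then the $f_j$ have a common zero.
\end{theorem}

\paragraph{2. The method.} We take $x=-W/W^*$, where
\begin{equation}\label{eq}
\tr W=2Y,\qquad W=\xi_1\cdots\xi_m\in\OO_E,\qquad Y=\xi_{m+1}\cdots\xi_{2m}\in\OO_F,
\end{equation}
and $m$ is much larger than $n$. Then $1-x=2Y/W^*$, so $f_j(1-x)$ is a sum of terms each involving at most $n$ of the $\xi_i$. We show that in a random solution of (\ref{eq}) any $2n$ of the factors are almost independent, and interact only through their sizes. So an average of $f_if_j$ over solutions behaves like a polynomial in archimedean logarithms, and the assumption on the $g_j$ applies.

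Several of these ideas have a history. Zagier \cite{Z91} produced admissible elements from the abundance of solutions of unit equations; the difficulty is to show that their classes are non-zero. Theorem \ref{indep} is in the spirit of Erd\H os's characterization of the logarithm among additive functions \cite{E}. Solutions of $a+b=c$ in integers without large prime factors were counted by the circle method in \cite{LS,H}. Prescribing the trace of a product goes back to Fouvry and Iwaniec \cite{FI}, and Lemma \ref{ms} resembles Kaufman's argument on projections \cite{K}. Exceptional characters are removed by Linnik's large sieve argument.

\paragraph{3. The structure of the paper.} Section \ref{s2} deduces the main results from Theorem \ref{indep}. Section \ref{s3} reduces that theorem to a counting statement, Proposition \ref{count}. The factors $\xi_i$ are chosen in Section \ref{s4}, and the count is carried out in Section \ref{s5}.

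\section{From independence to $K$-theory}\label{s2}

\paragraph{1. Rationality.} The equations $(A_k)$ have real coefficients, so we first check that they have enough rational solutions.

\begin{lemma}\label{rat}
Let $X\subset L-\{0,1\}$ be finite. The solutions of $(A_1),\dots,(A_{n-1})$ in $\R[X]$ are spanned by the solutions in $\Q[X]$.
\end{lemma}

\begin{proof}
Let $Y_k\subset\Q[X]$ be defined by $(A_1),\dots,(A_k)$. We show by induction that the real solutions of these equations form $Y_k\otimes\R$. This is clear for $k=1$. If $y\in Y_{k-1}$, then $P_{n-k}y:=\sum c_xP_{n-k}(x)\{x\}$ is $k$-admissible. So on $Y_{k-1}\otimes\R$ the left side of $(A_k)$ is the real extension of the $\Q$-linear map $y\mapsto[P_{n-k}y]$, followed by the injective map of Theorem \ref{known}a). The common kernel of these maps is $Y_k\otimes\R$.
\end{proof}

\paragraph{2. The functions $g_{k,v}$.} For each infinite place $v$ of $F$ choose an embedding $\sigma_v$ of $L$ above it. Put $g_{k,v}(x)=\LL_k(\sigma_vx)$ for $2\le k\le n$, omitting the pairs with $k$ even and $\sigma_v$ real. By (\ref{sym}), each function $\LL_k(\sigma x)$ on $T(F)$ is either zero or $\pm g_{k,v}$ for some $v$. By Theorem \ref{known}a), the functionals $r_n\circ\sigma_v$, with the same omissions, are coordinates on $K^T\otimes\R$.

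\begin{lemma}\label{alg}
The $g_{k,v}$ and the coordinates of $\Log(1-x)$ are algebraically independent functions on $\Omega$.
\end{lemma}

\begin{proof}
Recall that $\log z,\Li_1(z),\dots,\Li_n(z)$ are algebraically independent. Indeed, for each $j\in\Z$ there is a loop whose monodromy fixes $\log z$ and adds $2\pi i(\log z+2\pi ij)^{k-1}/(k-1)!$ to each $\Li_k$. These translations generate a Zariski dense subgroup of $\C^n$.

We may take $\Omega$ to be a product over the places and treat one place $v$. Put $z=\sigma_vx$, and regard $z,\bar z$ as independent variables if $v$ is complex. Give index $0$ to $\log$ and index $k$ to $\Li_k$. Our functions amount to $\log|z|$, which is absent when $z$ is confined to the circle, together with $\log|1-z|$ and the $g_{k,v}$. Each of them is a non-zero linear form in functions of one index plus a polynomial in functions of smaller index, and no index occurs twice. On the circle this uses that $\Li_k(1/z)+(-1)^k\Li_k(z)$ is a polynomial in $\log z$. Such a triangular family is algebraically independent.
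\end{proof}

\paragraph{3. Proof of Theorem \ref{main}.} By Lemma \ref{alg}, Theorem \ref{indep} applies to the functions $1$ and $g_{k,v}$. Let $X$ be the resulting finite set (\ref{X}). Suppose that the classes of admissible elements of $\Q[X]$ do not span $K^T$. Then some non-zero real combination $\sum a_vg_{n,v}$ vanishes on these elements. By Lemma \ref{rat} it vanishes on all real solutions of the $(A_k)$, so it is a linear combination of these equations. Thus
\[
\sum_va_vg_{n,v}(x)+\sum_{k<n}\sum_vf_{k,v}\,g_{k,v}(x)+f_1=0\qquad(x\in X),
\]
where $f_1$ and the $f_{k,v}$ are polynomials of degree at most $n$ in homomorphisms evaluated at $x$ and $1-x$. Since $x=-(1-x)/(1-x)^*$, they are polynomials of degree at most $n$ in $1-x\in E^\times$. By Theorem \ref{indep} all the coefficients have a common zero. So the constants $a_v$ vanish, a contradiction. \qed

\paragraph{4. Proofs of Corollary \ref{det} and Theorem \ref{clausen}.} For the corollary, apply Theorem \ref{main} to $F\times F$ and use Theorem \ref{known}b). For a CM field, apply it instead to $F$ over its maximal real subfield; then $K^T=K_{2n-1}(F)_\Q$.

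For the theorem, let $\xi\in K_{2n-1}(F)_\Q$ and $\sigma:F\to\C$. Let $E\subset\C$ be the compositum of $\Q(i)$, $\sigma F$ and $\bar\sigma F$. Its degree is at most $2d^2$ and its root discriminant is at most $2|d_F|^{2/d}$. View it as a quadratic extension of $E\cap\R$, so that $*$ is complex conjugation and the rational points of $T$ lie on the unit circle. The class
\[
\tfrac12\bigl(\sigma\xi+(-1)^{n-1}(\sigma\xi)^*\bigr)
\]
lies in $K^T$, and its regulator for the inclusion $E\subset\C$ is $r_n(\sigma\xi)$. Apply Theorem \ref{main}, choosing $\Omega$ so that $x\in e^{iJ}$ at this place. Only finitely many triples occur for given $d$ and $J$. So every $r_n(\sigma\xi)$ is a combination of Clausen values of the required kind, and Theorem \ref{known}b) finishes the proof. \qed

\section{Products of many factors: proof of Theorem \ref{indep}}\label{s3}

\paragraph{1. The counting statement.} Let $m$ be a large integer. Put $R_i=E$ for $1\le i\le m$ and $R_i=F$ for $m<i\le2m$. Let $V=V_E\oplus V_F$. We write $\|\cdot\|$ for the maximum of the absolute values over all places. Let $u_i$ be independent and uniform in the cubes $\|u\|\le1$ of $V_{R_i}\subset V$. For $I\subset\{1,\dots,2m\}$ with $|I|\le2n$, let $\kappa_I$ be the density of $m^{-1/2}\sum_{i\notin I}u_i$ on $V$.

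As $m\to\infty$, the $\kappa_I$ converge to a fixed Gaussian density $\Gamma$, uniformly together with their derivatives of order at most $2n+1$. This follows by Fourier inversion and dominated convergence, using $|\sin t/t|\le(1+t^2/3)^{-1/2}$.

For $s\in E_\infty^\times$ with $\tr s$ invertible, put
\[
x(s)=-s/s^*,\qquad t(s)=\bigl(\Log s,\ \Log(\tr s/2)\bigr)\in V.
\]

\begin{proposition}\label{count}
Fix $n$, the real algebras $E_\infty/F_\infty$, a finite set $\mathcal S$ of such points $s$, and $m\ge m_0(n,d)$. If $\log H/\log2D$ is large enough in terms of these data, then there exist:

a) finitely supported probability measures $\mu_i$ on $\OO_{R_i}\cap R_i^\times$, on whose supports the vectors $a_i=\Log(\xi_i/H)$ satisfy $\|a_i\|\le2m^{-1/2}$;

b) for each $s\in\mathcal S$, a positive measure $\nu_s$ on the support of $\mu=\prod\mu_i$, carried by solutions of (\ref{eq}) with $\|H^{-m}W-s\|\le1/m$.

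They have the following property. For $|I|\le2n$, the projection of $\nu_s$ to the coordinates in $I$ has density
\begin{equation}\label{marg}
\kappa_I\Bigl(t(s)-\sum_{i\in I}a_i\Bigr)+O_{n,d}(2^{-m})
\end{equation}
with respect to $\prod_{i\in I}\mu_i$, at every point of its support.
\end{proposition}

We assume this for the rest of the section. Here $o(1)$ refers to $m\to\infty$. All estimates are uniform in $E/F$ and $H$, and implied constants do not depend on $m$.

\paragraph{2. Functions of low degree.} Say that a function of $(\xi_1,\dots,\xi_{2m})$ has \emph{degree at most $n$} if it is a sum of functions of at most $n$ of the variables. Let $\|f\|_2$ be the norm in $L^2(\mu)$.

\begin{lemma}\label{poly}
Let $f,f'$ be real functions of degree at most $n$ and norm at most $1$. There is a polynomial $M_{f,f'}$ on $V$, of degree at most $2n$ and with coefficients $O(1)$, such that
\[
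\int ff'\,d\nu_s=(\Gamma M_{f,f'})(t(s))+o(1)\quad(s\in\mathcal S),\qquad
\int_V\Gamma M_{f,f'}=\int ff'\,d\mu .
\]
\end{lemma}

\begin{proof}
Use the orthogonal decomposition $f=\sum_{|I|\le n}f_I$ of Hoeffding \cite{Ho}. Here $f_I$ depends only on the variables in $I$ and has mean zero in each of them. Group the pairs $(I,J)$ according to $K=I\cap J$. Since $\sum_{I\supset K}m^{-|I-K|}=O(1)$, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{schur}
\sum_{I,J}m^{-|I\triangle J|/2}\|f_I\|_2\|f'_J\|_2
\ll\sum_K\Bigl(\sum_{I\supset K}\|f_I\|_2^2\Bigr)^{1/2}\Bigl(\sum_{J\supset K}\|f'_J\|_2^2\Bigr)^{1/2}\le2^n.
\end{equation}

Evaluate $\int f_If'_J\,d\nu_s$ by (\ref{marg}) for the set $I\cup J$. The error terms add up to $O(m^n2^{-m})$. Put $k=|I\triangle J|$, and expand $\kappa_{I\cup J}(t-\sum a_i)$ at $t=t(s)$ to order $k$, with remainder $O(m^{-(k+1)/2})$. A Taylor term which omits $a_i$ for some $i\in I\triangle J$ integrates to zero against $f_If'_J$. The only other term is the mixed derivative
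\[
(-1)^k\Bigl(\prod_{i\in I\triangle J}\partial_{a_i}\Bigr)\kappa_{I\cup J}(t).
\]
Replacing $\kappa_{I\cup J}$ by $\Gamma$ changes it by $o(m^{-k/2})$. By (\ref{schur}) the total error is $o(1)$, and the main term is
\[
\Gamma(t)M_{f,f'}(t):=\sum_{I,J}(-1)^{|I\triangle J|}\int f_If'_J\,\Bigl(\prod_{i\in I\triangle J}\partial_{a_i}\Bigr)\Gamma(t)\,d\mu .
\]
This defines a polynomial of degree at most $2n$, whose coefficients are bounded by (\ref{schur}). Integration over $V$ leaves only the terms with $I=J$.
\end{proof}

\paragraph{3. End of the proof of Theorem \ref{indep}.} For $x\in\Omega$ and $b\in F_\infty^\times$, the point $s=b/(1-x)^*$ satisfies $x(s)=x$ and $\tr s=b$. Suppose that polynomials $M_j$ on $V$ satisfy $\sum M_j(t(s))g_j(x(s))=0$ at all these points. Fixing $b$ and using the assumption on the $g_j$, we get $M_j(\,\cdot\,,\Log(b/2))=0$. Hence $M_j=0$. Since polynomials of degree at most $2n$ form a finite-dimensional space, there is a finite set $\mathcal S$ of these points such that
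\begin{equation}\label{test}
\max_j\|M_j\|\ll\max_{s\in\mathcal S}\Bigl|\sum_jM_j(t(s))g_j(x(s))\Bigr|\qquad(\deg M_j\le2n),
\end{equation}
where $\|M\|$ is the largest absolute value of a coefficient.

Apply Proposition \ref{count} with this $\mathcal S$, a large $m$, and $H=(2D)^{C_m}$. On the support of $\nu_s$ the point $x=-W/W^*\in T(F)$ equals $x(s)+o(1)$, so it lies in $\Omega$. Its height is at most $m\log H+2\sqrt m$. Thus $x\in X$ once $C$ is large in terms of $m$.

Regard each $f_j$ as the function $f_j(2Y/W^*)$ on the whole support of $\mu$. It has degree at most $n$. If these functions all vanish, we have found a common zero. Otherwise rescale and renumber them so that $\|f_1\|_2=\max\|f_j\|_2=1$.

Multiply the relation $\sum f_jg_j(x)=0$ by $f_1$ and integrate against $\nu_s$. By Lemma \ref{poly}, $\int f_j^2\,d\nu_s=O(1)$. So $g_j(x)$ may be replaced by $g_j(x(s))$ with an error $o(1)$, and we obtain
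\[
\sum_jM_{f_1,f_j}(t(s))\,g_j(x(s))=o(1)\qquad(s\in\mathcal S).
\]
By (\ref{test}), $\|M_{f_1,f_1}\|=o(1)$. But $\int\Gamma M_{f_1,f_1}=1$. This is a contradiction for an $m$ depending only on the data listed in the theorem. \qed

\section{The choice of the factors}\label{s4}

\paragraph{1. Conventions.} From now on $m$ is fixed, and large in terms of $n$ and $d$. The symbol $o(1)$ refers to $\log H/\log2D\to\infty$, and $A\lap B$ means $A\le H^{o(1)}B$. In particular $D\lap1$. Implied constants may depend on $m$ unless a subscript says otherwise, but exponents written as $O(1)$ depend only on $n$ and $d$. Let $\eta=\eta(d)>0$ be small, and put
\[
z=H^\eta,\qquad \ell=\lfloor Hz^{-1/(100d)}\rfloor,\qquad Q_0=z^{1/(100d)^2},\qquad Q=H^{20nd^2}.
\]

Let $R$ be $E$ or $F$, of degree $e\le2d$ and with maximal order $\OO$. Let $\Nm$ be the absolute value of the norm to $\Q$. Non-zero elements of $\OO$ have $\|\xi\|\ge1$. So Minkowski's second theorem gives a basis $\omega_1,\dots,\omega_e$ with $\|\omega_j\|\lap1$, and the coordinate norm agrees with $\|\cdot\|$ up to $H^{o(1)}$. Call $w\in\OO_E$ \emph{primitive} if $w$ and $w^*$ generate the unit ideal.

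We often use the following form of the divisor bound.
\begin{equation}\label{div}
\parbox{0.85\textwidth}{Let $k$ be fixed. If $k$ independent random elements of $\OO$ have all conjugates of size $\asymp H$ and all atoms $\lap H^{-e}$, then the atoms of their product are $\lap H^{-ke}$.}
\end{equation}
Indeed, a value of the product has $\lap1$ ideal divisors. Each of them has $O(1)$ generators of the given size, because their ratios are algebraic integers of bounded degree with bounded conjugates.

\paragraph{2. Cells and characters.} Tile $R_\infty$ by the translates of $\ell\sum[0,1)\omega_j$ under $\ell\OO$, called \emph{cells}. Let $\widetilde\xi_i\in(R_i)_\infty^\times$ be independent, with $\Log(\widetilde\xi_i/H)=u_i/\sqrt m$ and with independent uniform signs and phases. We consider only the cells which contain $\widetilde\xi_i$ with positive probability. There are $\lap z^{1/50}$ of them, and each has probability $\lap(\ell/H)^e$.

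The \emph{level} of a character $\chi$ of $\widehat\OO^\times$ is the least integer $q\ge1$ such that $\chi$ factors through $(\OO/q)^\times$. We view $\chi$ as a function on $\OO/q$, extended by zero.

Let $G$ be the quotient of $R_\infty^\times$ by the elements all of whose components lie in $\exp(10m\Z)$. It is compact, and its identity component is an $e$-dimensional torus. The \emph{frequency} of a character $\lambda$ of $G$ is the sup norm of the corresponding vector in $\Z^e$. Let $\Psi$ be the set of functions $\chi\lambda$ on $\OO\cap R^\times$ with level and frequency at most $Q^2$.

\begin{lemma}\label{meas}
There are probability measures $\mu_{i,\mathcal C}$ on the integral points of the cells $\mathcal C$ with the following properties. Draw $\xi_i$ from $\mu_{i,\mathcal C}$, where $\mathcal C$ is the cell of $\widetilde\xi_i$, and let $\mu_i$ be its law. Say that a prime is \emph{used by $i$} if it divides $\Nm\xi$ for some $\xi$ in the support of $\mu_i$.

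a) Used primes exceed $z$, and no prime is used by two indices. For $i\le m$, $\xi_i$ is primitive. The atoms of $\mu_i$ are $\lap H^{-e}$, and $\PP(p\mid\Nm\xi_i)\lap1/z$ for every prime $p$.

b) For every cell, $\sum|\int\chi\,d\mu_{i,\mathcal C}|^2\le1/4$, where the sum is over $\chi\ne1$ of level at most $Q_0$.

c) There is $\delta=\delta(n,d)\in(0,\eta/8]$ such that $|\EE\,\psi(\xi_i)|\le2H^{-\delta}$ for all $i$ and all $\psi\in\Psi$ whose level is divisible by a prime used by some index.
\end{lemma}

\begin{proof}
\emph{Step 1: sieving.} Call $\xi$ \emph{rough} if $\Nm\xi$ has no prime factor $\le z$. The condition $p\mid\Nm\xi$ has density $g(p)\le1-(1-1/p)^{2d}$. Put $v_0=\prod_{p\le z}(1-g(p))\gg(\log H)^{-2d}$. If $\eta$ is small in terms of $d$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives functions
\[
\beta^\pm(\xi)=\sum_{l\mid\Nm\xi,\ l\le H^{1/8}}c_l^\pm,\qquad|c_l^\pm|\le1,\qquad\beta^-\le1_{\rm rough}\le\beta^+,
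\]
whose means over $\widehat\OO$ lie between $0.99v_0$ and $1.01v_0$.

Let $\chi,\chi'$ have level at most $Q_0$. The average of $\beta^\pm\chi\overline{\chi'}$ over a cell differs from its mean over $\widehat\OO$ by $O(H^{1/4}Q_0^2/\ell)=O(H^{-1/2})$. That mean vanishes for $\chi\ne\chi'$, since $\beta^\pm$ is invariant under $\widehat\OO^\times$. There are at most $Q_0^{2d+1}$ characters. So their Gram matrix for the weight $\beta^+$ on a cell has norm at most $1.02v_0$, while the rough points have density at least $0.98v_0$. By duality, the averages of the characters over the rough points of a cell have square sum at most $1.02/0.98$. The non-trivial characters therefore contribute less than $0.05$.

\emph{Step 2: colouring.} Give each prime an independent uniform colour in $\{1,\dots,2m\}$. The norm of a rough point $\xi$ has $r\le3d/\eta$ distinct prime factors. Put $w_i(\xi)=(2m)^r$ if they all have colour $i$, and $w_i(\xi)=0$ otherwise. These weights are bounded, have expectation $1$, and are independent for points with coprime norms.

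A prime ideal above $p$ omits some $\omega_j$. Counting along lines in this direction, we see that $p\mid\Nm\xi$ holds on a proportion $O(1/p+1/\ell)$ of a cell. Hence the average of $w_i\chi$ over the rough points of a cell has variance $\lap1/z$. By Chebyshev's inequality it is within $z^{-1/4}$ of the average of $\chi$, except with probability $\lap z^{-1/2}$. There are at most $z^{1/10}$ triples $(i,\mathcal C,\chi)$ with $\chi$ of level at most $Q_0$, so some colouring works for all of them.

Fix this colouring, and normalize $w_i1_{\rm rough}$ on each cell. The resulting measures satisfy a) apart from primitivity, and they satisfy b) with the bound $0.06$.

\emph{Step 3: the large sieve.} Consider the Gram matrix of $\Psi$ on the points $\xi\in\OO$ with $\|\Log(\xi/H^k)\|\le5m$, taken with the weight $\Nm(\xi/H^k)^{-1}$. Split each entry into residue classes and replace the sums by integrals. The error is $\lap Q^6H^{ke-k}$. The main term vanishes off the diagonal, because the region is a fundamental domain for $G$ and the weight gives Haar measure. Since $|\Psi|\le Q^{O(1)}$, the matrix has norm $\lap H^{ke}$ for a suitable $k=k(n,d)\le m$. Apply duality to the law of a product of $k$ independent copies of $\xi_i$. By (\ref{div}),
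\[
\sum_{\psi\in\Psi}|\EE\,\psi(\xi_i)|^{2k}\lap1 .
\]
Put $\delta=\eta/(8k)$. Then only $\lap z^{1/4}$ pairs $(i,\psi)$ satisfy $|\EE\,\psi(\xi_i)|>H^{-\delta}$. Call a prime $p>z$ \emph{bad} if it divides the level of such a $\psi$. The points whose norm has a bad factor have mass $\lap z^{-3/4}$ in each cell.

\emph{Step 4: deletion.} Since $z>D$, a rough point of $\OO_E$ which is not primitive lies in $\mathfrak p\OO_E$ for a prime $\mathfrak p$ of $F$ with $z<\Nm\mathfrak p\lap H^d$. The points of $\mathfrak p\OO_E$ are $(\Nm\mathfrak p)^{1/d}$-separated. So a cell contains $\lap\sum_{\mathfrak p}(\ell^{2d}\Nm\mathfrak p^{-2}+1)\lap\ell^{2d}/z$ such points. Delete them, delete the points with a bad factor, and normalize again. Each measure changes by $\lap z^{-3/4}$ in total variation. Now a), b) and c) all hold.
\end{proof}

These $\mu_i$ satisfy Proposition \ref{count}a), since $\|\xi_i-\widetilde\xi_i\|\lap HQ_0^{-100d}$.

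\section{The circle method: proof of Proposition \ref{count}}\label{s5}

\subsection{The setup}

Put $N=H^m$. Fix $s\in\mathcal S$ and a smooth function $\varphi\ge0$ on $E_\infty$ with $\varphi(s)>0$, supported in a small neighbourhood of $s$ to be specified at the end.

Fix $I$ with $|I|\le2n$, and fix the values $\xi_i$ for $i\in I$. We call the other variables \emph{free}, and expectations are taken over them. Write $W=AW'$ and $2Y=BY'$, where $W'$ and $Y'$ are the products of the free variables. Let $\Pi$ be the product of the primes dividing $\prod_{i\in I}\Nm\xi_i$. Both $\Pi$ and $\Nm A$ are at most $H^{4nd+1}$. By Lemma \ref{meas}a), the free variables are invertible modulo $\Pi$, and every partial product of $W$ is primitive.

Let $\mathfrak d$ denote the different. Put $\TT=F_\infty/\mathfrak d_F^{-1}$, with its Haar probability measure, and $\ee(\theta)=\exp(2\pi i\Tr_{F/\Q}\theta)$. Let $q(\alpha)$ be the order of a torsion point $\alpha\in\TT$. Distinct points of order at most $Q^2$ are at distance at least $1/(DQ^4)$, which makes all decompositions $\theta=\alpha+\beta$ below unique. We have to evaluate
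\[
\mathcal N=\EE\bigl[\varphi(W/N)1_{\tr W=2Y}\bigr]=\int_\TT S_E(\theta)S_F(\theta)\,d\theta,
\]
where
\[
S_E(\theta)=\EE\,\varphi(W/N)\,\ee(\theta\tr W),\qquad S_F(\theta)=\EE\,\ee(-2\theta Y).
\]

\subsection{A mean square estimate}

There are only two factors in the integral, so the saving on the minor arcs has to come from an $L^2$ bound.

\begin{lemma}\label{ms}
Let $P\le Q$ be a fixed positive power of $H$. Let $\mathfrak m_P$ be the set of $\theta\in\TT$ which are not of the form $\alpha+\beta$ with $q(\Nm(A)\alpha)\le P$ and $\|\beta\|\le P/N$. Then
\[
\int_{\mathfrak m_P}|S_E|^2\lap P^{-1/(3d)}N^{-d}.
\]
\end{lemma}

We need two elementary facts. Congruences in $E_\infty$ are taken modulo $\mathfrak d_E^{-1}$.

\begin{lemma}\label{elem}
a) Let $w\in\OO_E\cap E^\times$ be primitive, let $\theta\in\TT$, and let $w\theta\equiv\beta$ with $\|w\|\|\beta\|\le1/H$. Then $\beta/w\in F_\infty$, and $\theta=\alpha+\beta/w$ with $2\alpha=0$.

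b) (Vinogradov.) Let $\vartheta,c\in\R$. Suppose that $\|\vartheta l+c\|_{\R/\Z}\le\varepsilon$ for at least $M/\Delta$ out of $M$ consecutive integers $l$, where $\varepsilon\Delta=o(1)$ and $\Delta=o(M)$. Then $\|q\vartheta\|_{\R/\Z}\ll\Delta^2\varepsilon/M$ for some $1\le q\le2\Delta$.
\end{lemma}

\begin{proof}
a) Write $w\theta=c+\beta$ with $c\in\mathfrak d_E^{-1}$. Then $w^*c-wc^*=w\beta^*-w^*\beta$ lies in $D^{-1}\OO_E$ and has size less than $1/D$, so it vanishes. Thus $\alpha=c/w\in F$. Both $w\alpha$ and $w^*\alpha$ lie in $\mathfrak d_E^{-1}$, hence so does $\alpha$. Therefore $2\alpha=\tr\alpha\in\mathfrak d_F^{-1}$.

b) Two of the given integers differ by some $q\le2\Delta$. Then $u=\|q\vartheta\|_{\R/\Z}\le2\varepsilon$, and we may assume $u>0$. A residue class modulo $q$ contains at most $(2Mu/q+2)\cdot4\varepsilon/u$ of the given integers. So $M/\Delta\le8\varepsilon M+8q\varepsilon/u$.
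\end{proof}

\begin{proof}[Proof of Lemma \ref{ms}]
Expanding $\varphi$ in an absolutely convergent Fourier series on $G$, we may replace $\varphi(W/N)$ by a character $\lambda(W)$. Write $W'=W_1W_2$, where $W_1$ has $\lfloor m/4\rfloor$ factors. Let $N_A,N_1,N_2$ be the powers of $H$ giving the sizes of $A,W_1,W_2$. Then $N_AN_1N_2=N$ and $N_AN_1/N_2\le H^{4n-m/2}$. Since $m$ is large, the smallness conditions of Lemma \ref{elem} hold in each application below.

Let $f$ be the law of $W_2$ multiplied by $\lambda$, and let $\widehat f$ be its Fourier transform on $E_\infty/\mathfrak d_E^{-1}$. The square of the absolute value of our sum is at most $\EE|\widehat f(AW_1\theta)|^2$. Write $f(w)=\phi(w/N_2)f_1(w)$, where $|\phi|\ge1$ on the range of $W_2/N_2$ and $\phi$ has a bounded Fourier transform supported in the unit ball. By Cauchy--Schwarz and (\ref{div}),
\[
|\widehat f(\vartheta)|^2\ll N_2^{2d}\int_{\|\beta\|\le1/N_2}|\widehat f_1(\vartheta+\beta)|^2d\beta,\qquad\int|\widehat f_1|^2\lap N_2^{-2d}.
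\]
So the integral in the lemma is $\lap\sup_\vartheta\EE\,{\rm meas}\,\Theta(W_1)$, where
\[
\Theta(w_1)=\{\theta\in\mathfrak m_P:\ Aw_1\theta\equiv\vartheta+\beta\text{ for some }\|\beta\|\le1/N_2\}.
\]
Lemma \ref{elem}a), applied to differences of points of $\Theta(w_1)$, gives ${\rm meas}\,\Theta(w_1)\lap N^{-d}$. It remains to show that $\Theta(W_1)$ is non-empty with probability less than $1/\Delta$, where $\Delta=P^{1/(3d)}$. Suppose not.

Take a non-zero $\tau=\omega_j-\omega_j^*$. It is invertible, $\tau^*=-\tau$, and $\|\tau^{\pm1}\|\lap1$. The element $\tau A^*w_1^*\cdot Aw_1\theta$ has trace zero. So if $\Theta(w_1)$ is non-empty, then
\[
\|\Tr_{E/\Q}(\tau A^*\vartheta\,w_1^*)\|_{\R/\Z}\lap N_AN_1/N_2 .
\]
By (\ref{div}), these $w_1^*$ fill a proportion at least $H^{-o(1)}/\Delta$ of a coordinate box of side $H^{o(1)}N_1$. In each coordinate direction some line has at least this density. Apply Lemma \ref{elem}b) on these $2d$ lines and multiply the resulting integers. We get $q\lap\Delta^{2d}$ such that $q\tau A^*\vartheta$ is congruent to an element of size $\lap q\Delta^2N_A/N_2$.

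Now take any $\theta\in\Theta(w_1)$, and put $b=q\tau^2AA^*\in\OO_F$. Then $w_1\cdot b\theta\equiv\beta'$ with $\|\beta'\|\lap q\Delta^2N_A/N_2$. By Lemma \ref{elem}a),
\[
\theta=\alpha+\frac{\beta'}{w_1b},\qquad2b\alpha=0,\qquad\Bigl\|\frac{\beta'}{w_1b}\Bigr\|\lap\frac{\Delta^2}N .
\]
Moreover $q(\Nm(A)\alpha)\le2q\,\Nm\tau\lap P^{2/3}$. This contradicts $\theta\in\mathfrak m_P$.
\end{proof}

\subsection{The local factors}

For characters $\chi$ of $\widehat\OO_E^\times$ and $\chi'$ of $\widehat\OO_F^\times$, put
\[
U_q(\chi,\chi')=\sum_{q(\alpha)=q}\ \iint\overline{\chi(u)\chi'(v)}\,\ee\bigl(\alpha(\tr(Au)-Bv)\bigr)\,du\,dv,
\]
where $u$ and $v$ are uniformly distributed units.

\begin{lemma}\label{local}
a) The sum of $U_q(1,1)$ over the $q\le Q$ composed of primes dividing $\Pi$ is $1+o(1)$.

b) There is a number $\mathfrak S\gg_d1$, independent of $I$ and of the fixed $\xi_i$, such that
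\[
\sum_{q\le Q_0}U_q(1,1)=\mathfrak S+o(1),\qquad\sum_{q\le Q_0}|U_q(\chi,\chi')|\ll_d\mathfrak S\quad\text{for all }\chi,\chi'.
\]
\end{lemma}

\begin{proof}
We have $U_q=\prod_pU_{p,v_p(q)}$, where $U_{p,j}$ is the same expression for the order $p^j$ and the $p$-components of the characters. By orthogonality,
\begin{equation}\label{part}
\Bigl|\sum_{l\le j}U_{p,l}\Bigr|\le\rho(p^j):=p^{jd}\,\PP\bigl(\tr(Au)\equiv Bv\bmod p^j\bigr),
\end{equation}
and the sum equals $\rho(p^j)$ if both $p$-components are trivial.

Let $j_0\ge1$ be minimal such that both components are defined modulo $p^{j_0}$. Unless both are trivial, $U_{p,j}=0$ for $j<j_0$. If $p$ is odd, one of $A,B$ is a unit at $p$. Averaging the corresponding variable over $1+p^{j-1}\OO$ shows that $U_{p,j}=0$ for $j>j_0$. For $p=2$, where $B/2$ is a unit, averaging $v$ over $1+2^{j-2}\OO_F$ gives the same for $j>j_0+1$.

Put $\rho_p=\rho(p)$ for odd $p$, and $\rho_2=\rho(4)$. For trivial characters $\sum_jU_{p,j}=\rho_p$. For odd $p$ and arbitrary characters, (\ref{part}) gives $\sum_j|U_{p,j}|\le1+|\rho_p-1|$. We now compute these densities.

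Let $p=2$. Given $u$, the congruence fixes $v$ modulo $2^{j-1}$, so $\rho(2^j)\le4^d$. Hence $\sum_j|U_{2,j}|\ll_d1$. The solution $Au=Bv/2=1$ gives $\rho_2\ge4^{-2d}$.

If $B$ is a unit at $p$, then $\rho_p=\PP(\tr(Au)\text{ is a unit at }p)\prod_{\mathfrak p\mid p}(1-1/\Nm\mathfrak p)^{-1}$, where $\mathfrak p$ runs over primes of $F$. For odd $p\nmid\Pi$ this is the product over $\mathfrak p\mid p$ of
\[
1-\frac1{(\Nm\mathfrak p-1)^2},\qquad1+\frac1{\Nm\mathfrak p^2-1},\qquad1+\frac1{\Nm\mathfrak p-1},
\]
according as $\mathfrak p$ is split, inert or ramified in $E$.

Let $p\mid\Pi$. Then $p>z>D$ is unramified, and $\rho_p=1+O_d(1/p)$. If $B$ is a unit at $p$, this holds because $A$ is primitive, so that $\tr(Au)$ is a non-zero linear form modulo each $\mathfrak p$. Otherwise $A$ is a unit at $p$, and it holds because each fibre of the trace modulo $\mathfrak p$ contains at most two non-units. There are $O(1)$ such primes and $\Pi\le Q$, which proves a).

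Put $\mathfrak S=\prod_{p\le Q_0}\rho_p$. The formulas above show that $\mathfrak S\gg_d1$, and that $1+|\rho_p-1|\le\rho_p(1+O_d(p^{-2}))$ for odd $p\le Q_0$. This gives the second claim of b). The terms with $q>Q_0$ in the expansion of $\mathfrak S$ contribute
\[
\ll Q_0^{-1/2}\prod_{2<p\le Q_0}\bigl(1+\sqrt p\,|\rho_p-1|\bigr)\ll Q_0^{-1/2}D^{O(1)}=o(1).\qedhere
\]
\end{proof}

\subsection{End of the proof of Proposition \ref{count}}

\paragraph{1. The minor arcs.} Let $\mathfrak M_0$ be the set of points $\alpha_0+\beta$ with $q(\alpha_0)\le Q$ prime to $\Pi$ and $\|\beta\|\le Q/N$. Let $\mathfrak M$ be the disjoint union of the sets $\alpha_1+\mathfrak M_0$, where $q(\alpha_1)\le Q$ is composed of primes dividing $\Pi$. The complement of $\mathfrak M$ lies in $\mathfrak m_P$ for $P=H^{15nd^2}$. By (\ref{div}), $\int_\TT|S_F|^2\lap H^{2nd}N^{-d}$. So by Lemma \ref{ms} the complement contributes $\lap H^{-3nd/2}N^{-d}$ to $\mathcal N$.

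\paragraph{2. Removing the primes of $\Pi$.} We claim that for $\theta=\alpha_0+\beta\in\mathfrak M_0$,
\begin{equation}\label{fact}
S_E(\theta+\alpha_1)=S_E(\theta)\int\ee(\alpha_1\tr(Au))\,du+O\bigl(Q^{O(1)}H^{-\delta m/2}\bigr).
\end{equation}
Expand $\ee(\alpha_1\tr(AW'))$ in characters $\chi_1(W')$ modulo $q(\alpha_1)$. The trivial character gives the main term. In the other terms, expand $\varphi(W/N)\ee(\beta\tr W)$ in characters $\lambda(W')$ of $G$. The derivatives of order $j$ of this function are $O_j(Q^j)$, so the frequencies above $Q^2$ contribute $O(H^{-m})$. We are left with $Q^{O(1)}$ expressions
\[
\EE\bigl[\chi_1\lambda(W')\,\ee(\alpha_0\tr(AW'))\bigr],\qquad\chi_1\ne1,
\]
with bounded coefficients.

Split such an expectation according to the set of free variables which are not invertible modulo $q(\alpha_0)$. By Lemma \ref{meas}a), each variable belongs to this set with probability at most $H^{-\delta}$. Fix the values of these variables, and expand the last factor in characters $\chi_0$ modulo $q(\alpha_0)$ of the product of the others. The level of $\chi_0\chi_1$ is at most $Q^2$ and is divisible by a used prime. So by Lemma \ref{meas}c) each remaining variable, restricted to its invertible values, contributes a factor at most $3H^{-\delta}$. The total is at most $Q^{2d}(4H^{-\delta})^{m-2n}$, which proves (\ref{fact}).

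The same argument applies to $S_F$, with a smooth cutoff equal to $1$ on the range of $Y/N$ in place of $\varphi$. The measure of $\mathfrak M$ is at most $Q^{O(1)}N^{-d}$, and $\delta$ does not depend on $m$. So for $m\ge m_0(n,d)$, Lemma \ref{local}a) gives
\[
\mathcal N=(1+o(1))\int_{\mathfrak M_0}S_ES_F+o(N^{-d}).
\]

\paragraph{3. Shrinking the major arcs.} On $\mathfrak M_0$, multiplication by $B$ is at most $2^d$-to-one and multiplies volumes by $\Nm B$. So Parseval's identity for $Y'$ and (\ref{div}) give $\int_{\mathfrak M_0}|S_F|^2\lap N^{-d}$.

Fix a smooth compactly supported $\Phi:F_\infty\to[0,1]$, equal to $1$ on the unit ball. Insert the weight $1_{q(\alpha_0)\le Q_0}\Phi(N\beta/Q_0)$ into the integral. Since $q(\Nm(A)\alpha_0)=q(\alpha_0)$, this changes the integrand only on $\mathfrak m_{Q_0}$. By Lemma \ref{ms} the error is $o(N^{-d})$. We have $d\theta=|d_F|^{1/2}d\beta$, where $d\beta$ is the self-dual measure on $F_\infty$. With $Z=\tr W-2Y$, the integral becomes
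\begin{equation}\label{low}
|d_F|^{1/2}N^{-d}\ \EE\Bigl[\varphi(W/N)\,Q_0^d\,\widehat\Phi(Q_0Z/N)\sum_{q(\alpha)\le Q_0}\ee(\alpha Z)\Bigr].
\end{equation}

\paragraph{4. The main term.} In the arguments of $\varphi$ and $\widehat\Phi$, replace each free $\xi_i$ by $\widetilde\xi_i$, and denote the resulting quantities by tildes. This changes the expectation by $\lap Q_0^{2d+2-100d}=o(1)$. Now condition on the $\widetilde\xi_i$. The free variables are invertible modulo every $q\le Q_0$, so the conditional expectation of the sum over $\alpha$ is
\[
\sum_{\chi,\chi'}\EE\chi(W')\ \EE\chi'(Y')\sum_{q\le Q_0}U_q(\chi,\chi'),
\]
where the levels are at most $Q_0$. By Lemma \ref{meas}b), $\sum_{\chi\ne1}|\EE\chi(W')|\le2^{2n-m}$, and likewise for $Y'$. By Lemma \ref{local}b) the displayed sum is $\mathfrak S(1+O_{n,d}(2^{-m}))$.

Put $a=\sum_{i\in I}a_i$. The pair $(\widetilde W/N,\widetilde Y/N)$ has the continuous, compactly supported density $\kappa_I(\Log(\cdot)-a)$ with respect to a fixed Haar measure on $E_\infty^\times\times F_\infty^\times$. Since $\int\widehat\Phi=1$, we get, uniformly in $a$,
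\[
\EE\bigl[\varphi(\widetilde W/N)\,Q_0^d\,\widehat\Phi(Q_0\widetilde Z/N)\bigr]=\int\kappa_I(t(s')-a)\,d\varpi(s')+o(1).
\]
Here $\varpi$ is $\varphi$ times a fixed positive smooth density near $s$. If $\widehat\Phi$ is replaced by $|\widehat\Phi|$, the main term is multiplied by $\int|\widehat\Phi|=O_d(1)$; this controls the contribution of the error $O_{n,d}(2^{-m})$ above.

Finally we specify $\varphi$. Its support is taken within distance $1/m$ of $s$, and so small that $\kappa_I(t(s')-a)$ varies on it by at most $2^{-m}$ for all $I$ and $a$. We scale it so that $\varpi$ has mass $1$. The $\kappa_I$ are $O_d(1)$, and $|d_F|^{1/2}\mathfrak S\gg_d1$. So (\ref{low}) yields
\[
\mathcal N=|d_F|^{1/2}\,\mathfrak S\,N^{-d}\bigl(\kappa_I(t(s)-a)+O_{n,d}(2^{-m})\bigr).
\]
Therefore the measure
\[
\nu_s=|d_F|^{-1/2}\,\mathfrak S^{-1}N^d\,\varphi(W/N)\,1_{\tr W=2Y}\cdot\mu
\]
has the projections (\ref{marg}). This proves Proposition \ref{count}, and with it Theorems \ref{indep}, \ref{main} and \ref{clausen}. \qed

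\end{document}
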